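\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\W}{\mathbb W}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
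\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\md}{\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\allowdisplaybreaks

\begin{document}

\title[$\Phi^4_3$ in random conductances]{A Quenched $\Phi^4_3$ Limit and a Mass Anomaly\\ on Supercritical Percolation Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the continuum limit of the weakly coupled $\varphi^4$ model on the infinite cluster of supercritical bond percolation on $\Z^3$, allowing i.i.d.\ elliptic weights on the open edges. The coupling constant and the bare mass are deterministic and are the same at every site. For almost every environment the field converges to the non-Gaussian $\Phi^4_3$ field. Besides the effective conductivity and the density of the cluster, the limit records one more feature of the medium. This is a shift of the mass, given by an explicit formula involving the energy of a corrector, and it is the counterpart of the area anomaly of the lifted random walk. The proof combines a concentration estimate for this corrector with a convergence criterion for $\varphi^4$ measures whose only regularity assumption is a Sobolev inequality.
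\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to show that a three-dimensional interacting field can be renormalized in a degenerate random medium without knowing the medium. We place the $\varphi^4$ model on a supercritical percolation cluster, tune a single deterministic bare mass, and prove that the quenched scaling limit is $\Phi^4_3$. The result covers every supercritical density and all values of the limiting coupling and mass.

Our starting point is the work of B\"aumler, Berger, Orenshtein and Slowik \cite{BBOS}. They show that the invariance principle for the random conductance model extends to the iterated It\^o integral of the walk. At this nonlinear level the medium leaves a trace, the area anomaly, which equals minus one half of the energy of the corrector. Among the uses of such methods they mention the homogenization of singular stochastic PDEs. There the nonlinear objects diverge, and the basic question is whether the subtraction of these divergences is compatible with homogenization.

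For the $\varphi^4$ model with lattice spacing $1/n$ the difficulty is easy to describe. Let $G$ be the Green function of the walk. Perturbation theory asks for a mass counterterm whose leading part at the site $x$ is $3\la nG(x,x)$. This quantity is random, and its fluctuations are of the same order as its mean. A model with one bare mass is therefore renormalized incorrectly at every site, by an amount of order $n$, whereas a change of order one in the mass already changes the limit. We show that these errors add up to a finite deterministic shift of the mass.

The proof has two independent parts. In the first we construct a corrector for the stationary field $G(x,x)$ and prove that it grows at most like $|x|^{5/6}$. Multiplying the field by the exponential of this corrector turns the large random potential into a small change of the conductances, and the mass shift is what remains. In the second part we prove that correctly renormalized $\varphi^4$ measures converge whenever their covariances do, under a uniform Sobolev inequality. No smoothness of the Green function is needed there, which matters because the Green function of a cluster is not smooth at the lattice scale.

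The $\Phi^4_3$ field was first constructed by Glimm and Jaffe \cite{GJ} and Feldman \cite{Fel}. Its approximation on the homogeneous lattice was studied by Park \cite{Park}, by Brydges, Fr\"ohlich and Sokal \cite{BFS} and, through regularity structures, by Hairer and Matetski \cite{HM}.

On percolation clusters the linear theory is well developed. Heat kernel bounds are due to Barlow \cite{Bar}, and the quenched invariance principle in all dimensions to Berger and Biskup \cite{BB} and Mathieu and Piatnitski \cite{MP}. Andres, Slowik and Sokol \cite{ASS} proved the scaling limit of the Gaussian free field, which corresponds to zero coupling. We rely on the quantitative theory of Armstrong and Dario \cite{AD} and Dario and Gu \cite{DG}.

For periodic coefficients, singular equations have been homogenized by Chen and Xu \cite{CX1,CX2}, by Chen, Fehrman and Xu \cite{CFX}, and by Hairer and Singh \cite{HS}. The last of these works includes the $\Phi^4_3$ equation, with counterterms that oscillate together with the coefficients. The random case is singled out in \cite{CFX} as a considerably harder problem. On rough metric measure spaces, Chen and Yang \cite{CY} treat the regime in which Wick ordering suffices, and this regime does not contain $\Phi^4_3$. We know of no earlier $\Phi^4_3$ limit in a random medium with a deterministic counterterm.

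Several ingredients are borrowed. Writing the field as a Gaussian martingale in the scale parameter plus a drift, removing the most singular part of the drift, and completing the square all follow Barashkov and Gubinelli \cite{BG1,BG2}. The use of an approximate solution of Polchinski's equation \cite{Pol} in such a representation appears in Gubinelli and Meyer \cite{GM}. It is known for linear equations that a large oscillating potential produces an effective constant, and that an exponential change of variables reveals it; see Bal \cite{Bal} and Hairer, Pardoux and Piatnitski \cite{HPP}. Our resampling estimates follow the approach of Gloria and Otto \cite{GO}.

\subsection{The model}
Let $\om=(\om_e)$ be conductances on the nearest-neighbor edges of $\Z^3$, with law $\prob$.

\begin{assumption}\label{ass}
The conductances are i.i.d.\ with values in $\{0\}\cup[\om_-,\om_+]$, where $0<\om_-\le\om_+<\infty$, and $\prob(\om_e>0)>p_c(\Z^3)$.
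\end{assumption}

Let $\cC$ be the infinite cluster of edges with positive conductance. Put $\theta=\prob(0\in\cC)$ and $\PP=\prob(\,\cdot\mid0\in\cC)$, with expectation $\EE$. For functions on $\cC$ set
\[
Lf(x)=\sum_y\om_{xy}(f(y)-f(x)),\qquad \cE(f,f')=\sum_e\om_e\nabla_ef\,\nabla_ef',
\]
where $\nabla_ef$ is the increment along $e$ and each edge is counted once. We write $\cE(f)=\cE(f,f)$. The walk generated by $L$ is transient, and $G(x,y)=G_x(y)$ denotes its Green function. If $\cF$ is the completion of the finitely supported functions under $\cE$, then $G_x\in\cF$ and $\cE(G_x,f)=f(x)$ for $f\in\cF$. Let $P^\om_{\rm GFF}$ be the law of the centered Gaussian field $(\varphi_x)_{x\in\cC}$ with covariance $G$.

Fix a bounded Lipschitz domain $D\subset\R^3$, and put $\La_n=\Z^3\cap nD$ and $\cC_n=\cC\cap\La_n$. For $\la>0$ and $r\in\R$ define the probability measure
\begin{equation}\label{eq:model}
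\nu_n^\om(\md\varphi)\propto\exp\Big(-\sum_{x\in\cC_n}\Big[\frac{\la}{4n}\varphi_x^4+\frac{r-a_n}{2n^2}\varphi_x^2\Big]\Big)P^\om_{\rm GFF}(\md\varphi),
\end{equation}
where
\begin{equation}\label{eq:an}
a_n=3\la\bar g\,n-6\la^2s_n,\qquad\bar g=\EE[G(0,0)],\qquad s_n=\EE\Big[\sum_{y\in\cC,\,|y|\le n}G(0,y)^3\Big].
\end{equation}
The counterterm $a_n$ depends neither on $x$ nor on $\om$. For constant conductances it is the usual counterterm of lattice $\Phi^4_3$. The rescaled field is
\[
\Phi_n=\theta^{-1}n^{-5/2}\sum_{x\in\cC_n}\varphi_x\,\delta_{x/n}.
\]

\subsection{The diagonal Green function and its corrector}
Let
\[
v(x)=(G(x,x)-\bar g)\one_{\{x\in\cC\}},\qquad\chi_\La(x)=\sum_{y\in\La}G(x,y)v(y)\quad(\La\subset\Z^3\text{ finite}).
\]
We show in Section~\ref{sec:corr} that $\chi_\La(x)-\chi_\La(0)$ has a limit $\chi(x)$ as $\La\uparrow\Z^3$. This \emph{corrector} has stationary increments and solves $-L\chi=v$ on $\cC$. The existence of the limit in the next definition is proved there as well.

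\begin{definition}
The \emph{mass anomaly} is
\begin{equation}\label{eq:Gamma}
\Gamma=-\frac12\,\EE\Big[\sum_y\om_{0y}\,\chi(y)^2\Big]-\lim_{R\to\infty}\EE\Big[\sum_{|y|\le R}G(0,y)^2v(y)\Big].
\end{equation}
\end{definition}

The first term is $-\frac12\|\chi\|^2_{L^2_{\rm cov}(\PP)}$ in the notation of \cite{BBOS}, and it has the same form as their area anomaly. The second term arises because the potential $v$ itself changes the variance of the field.

\section{Main results: the scaling limit of the interacting field}

Let $\bar a>0$ be the effective conductivity of the cluster. It is characterized by the asymptotics $G(x,y)\sim(4\pi\bar a|x-y|)^{-1}$.

\begin{theorem}\label{thm:main}
Let $s>3/2$.
\begin{enumerate}
\item[(i)] Suppose that $\om\equiv a>0$. For all $\la>0$ and $r\in\R$ the field $\Phi_n$ converges in law in $H^{-s}(\R^3)$ to a non-Gaussian limit. We denote it by $\Phi^4_3(a,\la,r)$.
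\item[(ii)] Suppose that Assumption~\ref{ass} holds. Then for $\prob$-almost every $\om$, for all $\la>0$ and $r\in\R$, under $\nu_n^\om$,
\[
\Phi_n\underset{n\to\infty}{\Longrightarrow}\Phi^4_3\big(\bar a,\ \theta\la,\ \theta(r+9\la^2\Gamma)\big)\qquad\text{in }H^{-s}(\R^3).
\]
All joint moments of the variables $\Phi_n(f)$, $f\in C_c^\infty(\R^3)$, converge as well.
\end{enumerate}
\end{theorem}

Part (i) is the classical lattice construction, here with a massless free field and with the interaction confined to $D$. It serves to fix the meaning of the limit, and our proof includes it. The new statement is (ii).

The anomaly vanishes for constant conductances. It does not vanish in general.

\begin{proposition}\label{prop:sign}
Let $\om_e=1+\delta\eta_e$, where the $\eta_e$ are i.i.d., bounded and centered, with variance one. Then there is $c>0$ such that $\Gamma\le-c\delta^2$ for all sufficiently small $\delta>0$.
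\end{proposition}

\begin{remark}
Corollary~\ref{cor:fields} below gives
\[
a_n=3\la\bar g\,n-\frac{3\theta\la^2}{8\pi^2\bar a^3}\log n+\mathrm{const}+o(1).
\]
Thus the linear divergence depends on the microscopic geometry through $\bar g$, while the logarithmic one involves only homogenized quantities. The theorem concerns the equilibrium field with interaction in a bounded macroscopic region. We make no claim about the dynamics or about the limit $D\uparrow\R^3$.
\end{remark}

\section{Sources of the corrector bounds: background and a construction}\label{sec:corr}

In this section $\|\cdot\|_p$ is the norm of $L^p(\prob)$, and estimates hold for all $p<\infty$ and $\ep>0$. The constants in $\lesssim$ depend only on $p$, $\ep$, $\om_\pm$ and $\prob(\om_e>0)$. We write $\br x=1+|x|$, and we identify an edge with one of its endpoints when measuring distances. Put $\bar G(x)=(4\pi\bar a|x|)^{-1}$ and $\bar G(0)=0$.

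\subsection{Known estimates and their moment form}

\begin{theorem}\label{thm:inputs}
For every $\ep>0$ there are $C<\infty$ and random variables $\cM_x\ge1$, with $\sup_x\|\cM_x\|_p\lesssim1$, such that the following hold almost surely.
\begin{enumerate}
\item[(i)] \textup{(Dario--Gu \cite[Theorem 2]{DG})} If $x,y\in\cC$ and $|x-y|\ge\cM_y$, then
\[
|G(x,y)-\bar G(x-y)|\le C|x-y|^{-2+\ep}.
\]
\item[(ii)] \textup{(Armstrong--Dario \cite[Theorem 2, case $k=0$]{AD})} If $\cM_x\le\rho\le R/2$ and $Lu=0$ on $\cC\cap B(x,R)$, then
\[
\inf_{c\in\R}\ \rho^{-3}\sum_{\cC\cap B(x,\rho)}|u-c|^2\le C(\rho/R)^2\,R^{-3}\sum_{\cC\cap B(x,R)}u^2.
\]
\item[(iii)] \textup{(See \cite[Chapters 7 and 8]{Gri})} We have $\dist(x,\cC)\le\cM_x$. If the cluster of $x$ is finite, then its diameter is at most $\cM_x$.
\end{enumerate}
\end{theorem}

We extend every function on $\cC$ to $\Z^3$ by averaging it over the set $\Pi_x$ of points of $\cC$ nearest to $x$. The function $G$ is extended in this way in each variable. The one exception is $v$, which remains zero off $\cC$. The extension commutes with lattice translations and reflections.

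Let $\om^e$ be obtained from $\om$ by resampling the edge $e$, and put $F^e=F(\om^e)$ and $\partial_eF=F^e-F$. Reveal the edges one at a time. The martingale increment of $F$ at the edge $e$ has norm at most $\|\partial_eF\|_p$. Burkholder's inequality and orthogonality therefore give, for $p\ge2$,
\begin{equation}\label{eq:ES}
\|F-\E F\|_p^2\lesssim\sum_e\|\partial_eF\|_p^2,\qquad|\Cov(F,F')|\le\sum_e\|\partial_eF\|_2\|\partial_eF'\|_2.
\end{equation}

Suppose that a random function $u$ is harmonic on $\cC\cap B(e,R)$, $R\ge2$, outside an event of probability $O(R^{-k})$ for every $k$. Then
\begin{equation}\label{eq:Lip}
\|\nabla_eu\|_p\lesssim R^{-1}\max_{y\in B(e,R)}\|u(y)\|_{2p}.
\end{equation}
Indeed, if $u$ is harmonic and $R\ge6\cM_e$, then Theorem~\ref{thm:inputs}(ii) with $\rho=3\cM_e$ gives $|\nabla_eu|\lesssim\cM_e^{5/2}R^{-1}(R^{-3}\sum u^2)^{1/2}$. The complementary event has probability $O(R^{-k})$, and H\"older's inequality handles both events.

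\begin{lemma}\label{lem:green}
For all $x,y\in\Z^3$ and all edges $e$,
\begin{gather}
\|G(x,y)-\bar G(x-y)\|_p\lesssim\br{x-y}^{-2+\ep},\qquad\|\nabla_eG_y\|_p\lesssim\br{e-y}^{-2},\label{eq:G01}\\
\|\partial_eG(x,y)\|_p\lesssim\br{x-e}^{-2}\br{y-e}^{-2},\qquad\|\partial_ev(x)\|_p+\|\partial_e\one_{\{x\in\cC\}}\|_p\lesssim\br{x-e}^{-4}.\label{eq:G2}
\end{gather}
\end{lemma}

\begin{proof}
For $y\in\cC$ the unit current $\om_e\nabla_eG_y$ is at most one in absolute value. Following a self-avoiding open path from $y$ out of $B(y,\cM_y)$, we get $G(x,y)\le G(y,y)\lesssim\cM_y^3$. So the extended $G$ has bounded moments. The first bound in \eqref{eq:G01} now follows from Theorem~\ref{thm:inputs}(i) and (iii), and the second from \eqref{eq:Lip}.

We turn to \eqref{eq:G2}. If both endpoints of $e$ lie in $\cC\cap\cC^e$, then $\cC=\cC^e$, and evaluating $(\cE-\cE^e)(G^e_x,G_y)$ gives
\begin{equation}\label{eq:rank}
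\partial_eG(x,y)=(\om_e-\om^e_e)\,\nabla_eG^e_x\,\nabla_eG_y.
\end{equation}
By \eqref{eq:G01} this has the required size. In every other case the two infinite networks are equal, or they differ by a finite piece attached through $e$ to a common vertex $z$. Such a piece does not change the Green function between common vertices. Hence $\partial_eG(x,y)=0$ unless $\Pi_x\ne\Pi_x^e$ or $\Pi_y\ne\Pi_y^e$.

By Theorem~\ref{thm:inputs}(iii), $\prob(\Pi_x\ne\Pi^e_x)\lesssim\br{x-e}^{-k}$ for every $k$. We may assume that $|x-e|\le|y-e|$. The event $\Pi_y\ne\Pi_y^e$ is then negligible. If $\Pi_y=\Pi_y^e$ and $\Pi_x\ne\Pi_x^e$, then $G_y(z)=G^e_y(z)$, so that
\begin{equation}\label{eq:dangle}
|\partial_eG(x,y)|\le|G_y(x)-G_y(z)|+|G^e_y(x)-G^e_y(z)|.
\end{equation}
Summing \eqref{eq:G01} along a lattice path shows that the right side has norm $\lesssim\br{x-e}^3\br{y-e}^{-2}$. The probability of the event supplies the decay in $x$. The last bound in \eqref{eq:G2} follows by taking $x=y$.
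\end{proof}

\subsection{From Green function estimates to a sublinear corrector}
Replacing $G$ by $\bar G$ in $\chi_\La$ costs $R^{1+\ep}$ when $\La$ has diameter $R$. This is just too much for our purposes, since we need an exponent below one.

\begin{proposition}\label{prop:chi}
Let $\La\subset\Z^3$ be finite and deterministic, and let $x\ne y$. Then
\begin{align}
\|\chi_\La(x)\|_p&\lesssim R^{5/6}\qquad\text{if }\La\subset B(x,R),\ R\ge1,\label{eq:chi1}\\
\|\chi_\La(y)-\chi_\La(x)\|_p&\lesssim|x-y|\,\big(|x-y|+\dist(x,\La)\big)^{-1/6}.\label{eq:chi2}
\end{align}
\end{proposition}

\begin{proof}
\textbf{Step 1: the mean.} Let $|z|$ be large, and put $H=G_z+G_{-z}$ and $s=|z|^{1/2}$. The law $\prob$ is invariant under $x\mapsto-x$ and $\E v(0)=0$. Therefore
\[
2\,\E[G(0,z)v(0)]=\Cov(H(0),v(0)).
\]
The function $\bar G(\cdot-z)+\bar G(\cdot+z)$ has zero gradient at the origin. So \eqref{eq:G01} gives $\|H(y)-2\bar G(z)\|_p\lesssim|z|^{-2+\ep}$ for $|y|\le s$. By \eqref{eq:Lip}, $\|\nabla_eH\|_p\lesssim|z|^{-5/2+\ep}$ for $|e|\le s/2$. Both \eqref{eq:rank} and \eqref{eq:dangle} hold with $H$ in place of $G_y$. The proof of Lemma~\ref{lem:green} then gives $\|\partial_eH(0)\|_2\lesssim|z|^{-5/2+\ep}$ for $|e|\le s/4$. Using \eqref{eq:G2} for the other edges, we obtain
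\begin{equation}\label{eq:covH}
\sum_e\|\partial_eH(0)\|_2\|\partial_ev(0)\|_2\lesssim|z|^{-5/2+\ep}+\sum_\pm\sum_{|e|>s/4}|e|^{-6}\br{e\pm z}^{-2}\lesssim|z|^{-5/2+\ep}.
\end{equation}
By \eqref{eq:ES} and stationarity, $|\E\chi_\La(x)|\lesssim R^{1/2+\ep}$ whenever $\La\subset B(x,R)$.

\textbf{Step 2: spatial averages.} Let $R$ be large and $\La\subset B(x_0,R)\setminus B(x_0,R/2)$. For $x\in B(x_0,R)$ let $\bar\chi(x)$ be the average of $\chi_\La$ over $\Z^3\cap B(x,R^{1/3})$. By Lemma~\ref{lem:green},
\[
\|\partial_e\chi_\La(x')\|_p\lesssim R\,\br{x'-e}^{-2}+\sum_{y\in\La}\br{x'-y}^{-1}\br{y-e}^{-4}.
\]
Averaged over $x'$, the first term is $\lesssim R(R^{1/3}+|x-e|)^{-2}$, whose $\ell^2$ norm in $e$ is $\lesssim R^{5/6}$. By Young's inequality the $\ell^2$ norm of the second term is $\lesssim R^{1/2}$. Together with \eqref{eq:ES} and Step 1, this gives $\|\bar\chi(x)\|_p\lesssim R^{5/6}$.

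\textbf{Step 3: pointwise values.} Keep $\La$ as in Step 2, so that $\chi_\La$ is harmonic in $B(x_0,R/2)$. Suppose that $\|\chi_\La\|_p\lesssim R^\gamma$ on $B(x_0,2^{-j}R)$ for all $p$, where $j\in\{1,2\}$. By \eqref{eq:Lip}, on $B(x_0,2^{-j-1}R)$ we have $\|\chi_\La-\bar\chi\|_p\lesssim R^{1/3}R^{\gamma-1}$, and hence
\[
\|\chi_\La\|_p\lesssim R^{5/6}+R^{\gamma-2/3}.
\]
We start from the trivial exponent $\gamma=2$ and apply this twice. The result is $\|\chi_\La\|_p\lesssim R^{5/6}$ on $B(x_0,R/8)$. One more use of \eqref{eq:Lip} gives $\|\nabla_e\chi_\La\|_p\lesssim R^{-1/6}$ for $e\ni x_0$. For bounded $R$ these estimates are trivial.

A general $\La$ is a union of such dyadic shells. Summing over them gives \eqref{eq:chi1} and $\|\nabla_e\chi_\La\|_p\lesssim\br{\dist(e,\La)}^{-1/6}$. To get \eqref{eq:chi2}, use \eqref{eq:chi1} for the part of $\La$ in $B(x,4|x-y|)$. For the remaining part, sum the gradient bound along a shortest lattice path from $x$ to $y$.
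\end{proof}

By \eqref{eq:chi2} the corrector $\chi$ exists in every $L^p(\prob)$. We need three more fields. They vanish off $\cC$, and for $x\in\cC$ they are
\begin{gather*}
\beta_\La(x)=-\sum_{y\in\La}G(x,y)^2v(y),\qquad\gamma_\La(x)=\beta_\La(x)-\frac12\sum_{e\ni x}\om_e(\nabla_e\chi_\La)^2,\\
\sigma_\La(x)=\sum_{y\in\La}\big(G(x,y)^3\one_{\{y\in\cC\}}-\theta\bar G(x-y)^3\big).
\end{gather*}

\begin{corollary}\label{cor:fields}
For $x\in\cC$,
\begin{equation}\label{eq:beta}
\beta_\La(x)=\sum_{e=\{y,z\}\subset\cC}\om_e\big(\chi_\La(y)+\chi_\La(z)-2\chi_\La(x)\big)(\nabla_eG_x)^2.
\end{equation}
There are stationary fields $\gamma$ and $\sigma$ with all moments such that
\begin{equation}\label{eq:stat}
\|\gamma_\La(x)-\gamma(x)\|_p+\|\sigma_\La(x)-\sigma(x)\|_p\lesssim\br{\dist(x,\La^c)}^{-1/7}.
\end{equation}
In particular $\Gamma=\EE\gamma(0)$ and $s_n=\theta\sum_{|y|\le n}\bar G(y)^3+\EE\sigma(0)+o(1)$.
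\end{corollary}

\begin{proof}
Put $j(y)=\sum_{e\ni y}\om_e(\nabla_eG_x)^2$. Then $\sum_yj(y)=2G(x,x)$ and $-L(G_x^2)=2G(x,x)\delta_x-j$. Since $G_x$ is bounded, $G_x^2\in\cF$. Hence $G_x^2=2G(x,x)G_x-\sum_yj(y)G_y$. Multiplying by $v\one_\La$ and summing gives \eqref{eq:beta}.

Suppose that $\dist(x,\La)\ge R\ge1$. By \eqref{eq:beta}, \eqref{eq:chi2} and \eqref{eq:G01},
\[
\|\beta_\La(x)\|_p\lesssim\sum_y\br y^{-3}(|y|+R)^{-1/6}\lesssim R^{-1/7}.
\]
Replacing $G$ by $\bar G$ in $\sigma_\La(x)$ costs $R^{-1+\ep}$. The remaining sum $\sum_{y\in\La}(\one_{\{y\in\cC\}}-\theta)\bar G(x-y)^3$ has norm $\lesssim R^{-3/2}$, by \eqref{eq:ES} and \eqref{eq:G2}. Since $\chi_\La$, $\beta_\La$ and $\sigma_\La$ are additive in $\La$, these bounds and \eqref{eq:chi2} give \eqref{eq:stat}.
\end{proof}

\section{Key lemma for Dirichlet forms on finite sets}\label{sec:key}

There is no environment in this section. Let $E$ be a finite set and let $m$ be a measure on $E$ with full support. Integrals, inner products, the norms $\|\cdot\|_p$ and the kernels of operators now refer to $m$. Fix $\la>0$ and put
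\[
d=\tfrac{31}{10},\qquad\alpha=\tfrac{d-2}2=\tfrac{11}{20},\qquad\delta=\tfrac1{20}.
\]
Taking $d$ slightly larger than $3$ leaves room for the irregular parts of a cluster.

\begin{condition}\label{cond}
The operator $A$ is self-adjoint on $L^2(m)$, and $e^{-\tau A}$ is sub-Markovian for $\tau>0$. The function $r:E\to\R$ and the operator $A$ satisfy
\[
m(E)\le c_0,\qquad\|f\|^2_{2d/(d-2)}\le c_0\br{f,Af}\ \text{ for all }f,\qquad\|r\|_p\le c_p\ \text{ for all }p\in[1,\infty).
\]
\end{condition}

Let $C=A^{-1}$, and let $\nu$ be the probability measure on $\R^E$ with density proportional to
\begin{equation}\label{eq:abstract}
\exp\Big(-\frac12\br{\phi,A\phi}-\int\Big[\frac\la4\phi^4+\frac12\Big(r-3\la C(x,x)+6\la^2\!\int C(x,y)^3\,\md y\Big)\phi^2\Big]\md x\Big).
\end{equation}

\begin{lemma}[Key lemma]\label{lem:key}
Let $(E_n,m_n,A_n,r_n)$ satisfy Condition~\ref{cond} with constants independent of $n$, where $E_n\subset\bar D$. Assume the following.
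\begin{enumerate}
\item[\textbf{(1)}] \textbf{Measure.} $m_n\to m\ne0$ weakly.
\item[\textbf{(2)}] \textbf{Covariance.} There is a kernel $C$, continuous at $m\otimes m$-almost every point, such that $m_n\otimes m_n(|C_n-C|>\eta)\to0$ for every $\eta>0$.
\item[\textbf{(3)}] \textbf{Mass.} $r_nm_n\to rm$ weakly.
\end{enumerate}
Then under $\nu_n$ the family $(\br{f,\phi})_{f\in C(\bar D)}$ converges in finite-dimensional distributions. The limit depends only on $(m,C,\la,r)$, and it is not Gaussian if $C$ is not of trace class on $L^2(m)$. Moreover there is $c<\infty$ such that, for all $n$ and $f$,
\begin{equation}\label{eq:laplace}
\log\int e^{\br{f,\phi}}\,\md\nu_n\le c\,(1+\|f\|_2^{4/3}).
\end{equation}
\end{lemma}

The proof is given at the end of the section. Its main step is that a cutoff at frequency $T$ changes the law of the process of scales only slightly in total variation, uniformly under Condition~\ref{cond}. Until then we drop $n$, and constants depend only on $\la$ and the numbers $c_p$.

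\subsection{Decomposition into scales}
For $t>0$ put
\[
P_t=e^{-A/t^2},\qquad C_t=A^{-1}P_t,\qquad\dot C_t=2t^{-3}P_t,\qquad J_t=\dot C_t^{1/2},
\]
and $\|f\|_{H^\sigma}=\|A^{\sigma/2}f\|_2$. The Sobolev inequality implies $A\gtrsim1$. By Nash's argument \cite{CKS} it also implies that the kernel $p_t$ of $P_t$ is $\lesssim t^d$. Hence, for $t\ge1$ and $1\le q\le q'\le\infty$,
\begin{equation}\label{eq:kernel}
\|P_t\|_{q\to q'}\lesssim t^{d/q-d/q'},\qquad0\le C_t(x,y)\lesssim t^{2\alpha},\qquad\int C_t(x,y)^3\md y\lesssim t^{4\alpha-2}=t^{1/5}.
\end{equation}
For $t\le1$ we have $p_t\lesssim e^{-c/t^2}$, so these scales contribute bounded amounts below. Integrating the first bound in $t$ gives $\|C(x,\cdot)\|_{5/2}\lesssim1$. Since $d/4<7/8$, it also gives $\|f\|_4\lesssim\|f\|_{H^{7/8}}$.

Let $\wick{y^k}$ denote Wick powers with respect to the variance $C_t(x,x)$. Put $b_t(x)=6\la^2\int C_t(x,y)^3\md y$ and $\rho_t=r+b_t$, and define
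\begin{align*}
V_t(y)&=\int\Big(\frac\la4\wick{y^4}+\frac12\rho_t\wick{y^2}\Big)+e_t,\qquad\nabla V_t(y)=\la\wick{y^3}+\rho_ty,\\
\cR_t(y)&=-\frac12\|J_t\nabla V_t(y)\|_2^2+\frac12\int\dot b_t\wick{y^2}+\dot e_t.
\end{align*}
The numbers $e_t$ vanish for $t\le1$ and are chosen in Lemma~\ref{lem:rem}. The function $\cR_t$ is the error that $V_t$ makes in Polchinski's equation.

Let $X$ be a standard Brownian motion in $L^2(m)$ under a measure $P$, with its natural filtration. Put $Y_t=\int_0^tJ_s\md X_s$, which has covariance $C_t$. It\^o's formula gives, for $T\le S\le\infty$,
\begin{equation}\label{eq:ito}
V_S(Y_S)=V_T(Y_T)+\int_T^S\br{J_t\nabla V_t,\md X_t}+\frac12\int_T^S\|J_t\nabla V_t\|_2^2\,\md t+\int_T^S\cR_t(Y_t)\,\md t.
\end{equation}

We shall work under measures for which $\md X=\md B+u\,\md t$, where $B$ is a Brownian motion and $u$ is adapted with $\int_0^\infty\|u_t\|_2^2\md t<\infty$ almost surely. Set $W_t=\int_0^tJ_s\md B_s$, $\W^k_t=\wick{W_t^k}$ and $I_t(u)=\int_0^tJ_su_s\md s$, and put
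\begin{gather*}
U_t=I_t(u),\qquad\Y_t=\int_0^t\dot C_s\W^3_s\,\md s,\qquad k_t=u_t+\la J_t\W^3_t,\qquad K_t=I_t(k),\\
N_t^2=N_t(k)^2=\int_0^t(1+s)^{-1/4}\|k_s\|_2^2\,\md s.
\end{gather*}
Thus $Y=W+U$ and $U=K-\la\Y$. The Cauchy--Schwarz inequality, applied to each eigenmode of $A$, gives
\begin{equation}\label{eq:K}
\|K_t\|_4\lesssim\|K_t\|_{H^{7/8}}\lesssim N_t,\qquad\|K_S-K_t\|_2\lesssim(1+t)^{-7/8}N_S\quad(t\le S).
\end{equation}

The symbols $\xi$ and $\xi_t$ denote nonnegative random variables, changing from line to line, all of whose moments are bounded by constants, uniformly in $t$. We have $\|\W^k_t\|_p\le\xi_t(1+t)^{k\alpha}$ for $p<\infty$. Since $3\alpha-3+\frac13<-1$, it follows that
\begin{equation}\label{eq:Y}
\sup_t\big(\|\Y_t\|_p+\|\Y_t\|_{H^{1/3}}+t^{1/3}\|\Y_\infty-\Y_t\|_2\big)\le\xi.
\end{equation}
Let $F_t=\nabla V_t(W_t+U)-\la U^3=\la(\W_t^3+3\W_t^2U+3W_tU^2)+\rho_t(W_t+U)$. By H\"older's inequality and \eqref{eq:kernel}, for $t\ge1$,
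\begin{equation}\label{eq:F}
\|J_t(F_t-\la\W^3_t)\|_2\le\xi_t\,t^{2\alpha-3/2}(1+\|U\|_4)^2,\qquad\|J_tU^3\|_2\lesssim t^{d/4-3/2}\|U\|_4^3.
\end{equation}
We note that $d/4<2\alpha$ and $2(2\alpha-\frac32)-\frac14=-1-\delta$. Finally, let $\cR^\circ_t(U)$ be the expression $\cR_t(W_t+U)$ with $\nabla V_t$ replaced by $F_t$.

The following estimate contains all the renormalization. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:rem}
There is a deterministic choice of $\dot e_t$ such that, for $t\ge1$ and simultaneously for all $K\in\R^E$, with $U=K-\la\Y_t$,
\begin{align*}
|\cR_t(W_t+U)|&\le\xi_t\,t^{-1-\delta}(1+\|K\|_{H^{7/8}})^6,\\
|\cR^\circ_t(U)|&\le\xi_t\,t^{-1-\delta}(1+\|K\|_{H^{7/8}}^2+\|K\|_4^4).
\end{align*}
The function $\dot e_t$ is integrable on $[1,\infty)$, and $|e_t|$ is bounded by a constant on each bounded interval.
\end{lemma}

\subsection{Removing the cutoff}
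For $T\in[1,\infty]$ let $Z_T=E_P[e^{-V_T(Y_T)}]$. Let $Q_T$ be the measure that has density $Z_T^{-1}e^{-V_T(Y_T)}$ up to time $T$, and under which $u_t=-J_t\nabla V_t(Y_t)$ after time $T$.

This equation does not explode, even at $t=\infty$. Indeed, along it the drift of $V_t(Y_t)-e_t$ is at most $\frac12\int\dot b_tY_t^2$. As $E$ is finite, this is at most $c_E(1+t)^{-3}(V_t(Y_t)-e_t+c_E)$, with $c_E$ depending on the data. So $Y$ stays bounded. By Girsanov's theorem and \eqref{eq:ito}, $Q_T$ is equivalent to $P$ and
\begin{equation}\label{eq:density}
\frac{\md Q_\infty}{\md Q_T}=\frac{Z_T}{Z_\infty}\exp\Big(-\int_T^\infty\cR_t(Y_t)\,\md t\Big).
\end{equation}
The law of $Y_\infty$ under $Q_\infty$ is $\nu$.

\begin{lemma}[Continuation]\label{lem:cont}
Let $T,M\ge1$, and suppose that $u_t=-J_t\nabla V_t(Y_t)$ for $t\ge T$. There is $\xi$ such that, on the event $\{N_T\le M,\ \xi T^{-\delta}(M+2)^6\le1\}$,
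\[
\int_T^\infty|\cR_t(Y_t)|\,\md t\le\xi T^{-\delta}(M+2)^6.
\]
Consequently $Z_S\gtrsim1$, uniformly in $S\in[1,\infty]$.
\end{lemma}

\begin{proof}
For $t\ge T$ we have $k_t=-J_t(F_t-\la\W_t^3+\la U_t^3)$. By \eqref{eq:K}--\eqref{eq:F} and Lemma~\ref{lem:rem},
\[
\frac{\md}{\md t}N_t^2+|\cR_t(Y_t)|\le\xi_t\,t^{-1-\delta}(1+N_t)^6.
\]
Take $\xi=T^\delta\int_T^\infty\xi_tt^{-1-\delta}\md t$. On the stated event $N_t$ cannot reach $M+1$, and the first claim follows.

For any adapted $u$ of almost surely finite energy,
\[
Z_S\ge E\exp\Big(-V_S(W_S+U_S)-\int_0^S\br{u,\md B}-\frac12\int_0^S\|u\|_2^2\,\md t\Big).
\]
To see this, stop $u$ when its energy reaches a given level, apply Girsanov's theorem, and let the level increase. Now take $u=-\la J\W^3$ on $[0,T]$, so that $N_T=0$, and $u=-J\nabla V$ afterwards. By \eqref{eq:ito}, for $S\ge T$ the exponent equals its value at $S=T$ minus $\int_T^S\cR_t$. If $T$ is a large constant, this integral is at most one with probability at least $1/2$. The value at $S=T$ has bounded moments. Hence $Z_S\gtrsim1$ for $S\ge T$. For $S\le T$ use Jensen's inequality.
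\end{proof}

Next we bound the drift under the interacting measure. The quartic term controls $U$ only at the final scale. To reach the intermediate scales we use the fact that reweighting by a function of $Y_S$ does not change the law of the bridge of $Y$.

\begin{lemma}[A priori bound]\label{lem:apriori}
Let $S\in[1,\infty]$ and $f\in\R^E$. Let $Q$ have density $Z^{-1}\exp(-V_S(Y_S)+\br{f,Y_S})$ with respect to $P$. For every $\eta>0$ there is a constant $M$, independent of $S$ and $f$, such that with $Q$-probability at least $1-\eta$,
\[
M^{-1}N_S^2\le-\log Z+M(1+\|f\|_2^{4/3}).
\]
\end{lemma}

\begin{proof}
By martingale representation and Girsanov's theorem, $\md X=\md B+u\,\md t$ under $Q$, and almost surely
\begin{equation}\label{eq:path}
-\log Z=V_S(Y_S)-\br{f,Y_S}+\int_0^S\br{u,\md B}+\frac12\int_0^S\|u\|_2^2\,\md t.
\end{equation}
Put $\cX=1+N_S^2+\sup_{t\le S}\|U_t\|_4^4$. This is almost surely finite.

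\textbf{Step 1: intermediate scales.} The operator $\Theta_t=C_tC_S^{-1}=\exp(-(t^{-2}-S^{-2})A)$ is sub-Markovian. Under $P$ the process $(Y_t-\Theta_tY_S)_{t\le S}$ is independent of $Y_S$. Under $Q$ it therefore has the same Gaussian law as $(W_t-\Theta_tW_S)_{t\le S}$.

Both processes are bounded in $L^{12}(m)$ by $\xi(1+t)^{7/12}$, simultaneously for all $t$. To see this, use $7/12>\alpha$ and sum over dyadic ranges $t\le\tau$. On such a range Doob's inequality controls $W_t$. Also $\|\Theta_tW_S\|_{12}\le\|\Theta_\tau W_S\|_{12}$, and $\Theta_\tau W_S$ has covariance at most $C_\tau$.

Let $\Delta_t=K_t-\Theta_tK_S$. Subtracting the two processes and using \eqref{eq:Y}, we get $\|\Delta_t\|_{12}\le\xi(1+t)^{7/12}$. On the other hand, \eqref{eq:K} and $0\le1-\Theta_t\le1-P_t$ give $\|\Delta_t\|_2\lesssim(1+t)^{-7/8}N_S$. In the interpolation $\|\Delta_t\|_4\le\|\Delta_t\|_2^{2/5}\|\Delta_t\|_{12}^{3/5}$ the powers of $t$ cancel. Therefore
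\begin{equation}\label{eq:sup}
\sup_{t\le S}\|U_t\|_4\le\|U_S\|_4+\xi\,\cX^{1/5}.
\end{equation}

\textbf{Step 2: completing the square.} Let $T_0\ge1$ and $T=T_0\wedge S$. We write $\xi'$ for a random variable whose moment bounds may depend on $T_0$. Put
\[
l_t=u_t+\one_{\{t>T\}}J_tF_t,\qquad\mathcal A=\frac\la4\|U_S\|_4^4+\frac14\int_0^S\|l_t\|_2^2\,\md t.
\]
We have $k=l+\la J\W^3$ before time $T$ and $k=l-J(F-\la\W^3)$ after it. So \eqref{eq:F} and \eqref{eq:sup} give
\begin{equation}\label{eq:XA}
\cX\le\xi(\mathcal A+\cX^{4/5})+\xi'.
\end{equation}
Insert \eqref{eq:ito} in \eqref{eq:path} and use $\br{U_t^3,J_tu_t}=\frac14\frac{\md}{\md t}\|U_t\|_4^4$. This gives
\begin{align*}
-\log Z=\mathcal A&+\Big[V_T(Y_T)-\frac\la4\|U_T\|_4^4\Big]+\Big[\int_0^S\br{l,\md B}+\frac14\int_0^S\|l\|_2^2\,\md t\Big]\\
&+\la\int_T^S\br{J_tU_t^3,\md B_t}+\int_T^S\cR_t^\circ(U_t)\,\md t-\br{f,Y_S}.
\end{align*}
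We bound the terms after $\mathcal A$ in order. The first bracket is cubic in $U_T$, so it is at least $-\xi'\cX^{3/4}$. The second bracket is at least $-\xi$, by the exponential supermartingale inequality. The next integral has quadratic variation $\lesssim\cX^{3/2}$, by \eqref{eq:F}. It is a time change of a Brownian motion $w$, and $\sup_s|w_s|(1+s)^{-7/12}\le\xi$, so its absolute value is at most $\xi\cX^{7/8}$. By Lemma~\ref{lem:rem}, $\int_T^S|\cR_t^\circ|\le\xi T_0^{-\delta}\cX$. Finally $|\br{f,Y_S}|\le\xi\|f\|_2\cX^{1/4}$. Hence
\begin{equation}\label{eq:AX}
\mathcal A\le-\log Z+\xi'\cX^{7/8}+\xi T_0^{-\delta}\cX+\xi\|f\|_2\cX^{1/4}.
\end{equation}

Choose $M_0\ge1$ so that the variables $\xi$ in \eqref{eq:XA} and \eqref{eq:AX} are at most $M_0$ with probability $1-\eta/2$. Then fix $T_0$ with $M_0^2T_0^{-\delta}\le1/2$. Then choose $M_1\ge1$ so that the variables $\xi'$ are at most $M_1$ with probability $1-\eta/2$. On the intersection of these events,
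\[
\frac{\cX}{2M_0}\le-\log Z+3M_1\cX^{7/8}+M_0\|f\|_2\cX^{1/4}.
\]
Young's inequality completes the proof.
\end{proof}

\begin{proposition}\label{prop:TV}
As $T\to\infty$, $\|Q_T-Q_\infty\|_{\rm TV}\to0$ uniformly under Condition~\ref{cond}.
\end{proposition}

\begin{proof}
Let $\eta>0$ be small. By Lemmas~\ref{lem:cont} and~\ref{lem:apriori} there is $M$ such that $Q_T(N_T\le M)\ge1-\eta$ for all $T\in[1,\infty]$. Consider the event
\[
\Big\{\int_T^\infty|\cR_t(Y_t)|\,\md t\le\eta\Big\}.
\]
For large $T$ it has probability at least $1-2\eta$ under $Q_T$, by Lemma~\ref{lem:cont}. The same holds under $Q_\infty$, by Lemma~\ref{lem:rem} and \eqref{eq:K}. Integrating \eqref{eq:density} over this event gives $Z_T/Z_\infty=1+O(\eta)$. So the density \eqref{eq:density} is $1+O(\eta)$ on the event, and the distance is $O(\eta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
The number $\log Z$ in Lemma~\ref{lem:apriori} is deterministic, and $Z_\infty\gtrsim1$. This gives \eqref{eq:laplace}. Under $Q_\infty$, the bounds \eqref{eq:K}, \eqref{eq:Y} and $C-C_T\le T^{-2}$ give
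\[
|\br{f,Y_\infty-Y_T}|\le\xi\,T^{-1/3}(1+N_\infty)\|f\|_2,
\]
and $N_\infty$ is tight. By Proposition~\ref{prop:TV} it is therefore enough to prove, for fixed $T$, that the law of $(\br{f,Y_T})_f$ under $Q_T$ has a limit which depends only on $(m,C,\la,r)$.

By Skorohod's theorem there are maps $\iota_n:[0,1]\to E_n$ with laws $m_n/m_n(E_n)$ that converge almost everywhere to a map $\iota$ with law $m/m(\bar D)$. Pull all functions and kernels back to $[0,1]$. The kernels $C_n$ converge in measure and are bounded in $L^{5/2}$. So the operators converge in Hilbert--Schmidt norm.

The function $x\mapsto(xe^{-1/(xT^2)})^{1/2}$ is Lipschitz on bounded subsets of $[0,\infty)$, so the square roots of the cutoff covariances converge in the same norm. Apply these square roots to one white noise on $[0,1]$. This couples the Gaussian fields $Y_T$ so that they converge in mean square in $L^2([0,1])$. Their pointwise variances are uniformly bounded. Hence the fields, their variances and the functions $b_T$ converge in every $L^p$.

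By (3) and the $L^2$ bound on $r_n$, the integral of $r_n\circ\iota_n$ against a square integrable function of $\iota$ converges to that of $r\circ\iota$. Thus $V_T(Y_T)-e_T$ and $\br{f,Y_T}$ converge in probability to the corresponding expressions built from $(m,C,\la,r)$. Since $V_T-e_T$ is bounded below uniformly in $n$, dominated convergence gives the claim.

Suppose finally that the limit is Gaussian. It is centered, so \eqref{eq:laplace} forces it to vanish. Let $(f_i)$ be an orthonormal basis of $L^2(m)$ consisting of continuous functions. We have $\phi=W_\infty+U_\infty$ with $\|U_\infty\|_2$ tight. Hence the limits in law of $\sum_{i\le j}\br{f_i,W_\infty}^2$ are tight as $j\to\infty$. For Gaussian variables this implies $\sum_i\br{f_i,Cf_i}<\infty$.
\end{proof}

\section{Using the corrector: the percolation setting}

We now prove Theorem~\ref{thm:main}. Constant conductances satisfy Assumption~\ref{ass}, so the two parts are treated together.

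Write $\chi_n=\chi_{\La_n}$, $\kappa=3\la/n$ and $d_y=1+\dist(y,nD)$. We write $F\preceq w$ if almost surely, for every $\ep>0$, we have $|F|\le Cn^\ep w$ with $C$ independent of $n$ and of the lattice points involved. By the Borel--Cantelli lemma, a bound that holds in every $L^p(\prob)$ holds almost surely up to a factor $(n+|y|)^\ep$, where $y$ is the farthest point involved. The exceptional null sets do not depend on $\la$ or $r$. Throughout, $x\in\cC_n$ and $n$ is large.

\subsection{Quenched bounds}
By \eqref{eq:G01},
\begin{equation}\label{eq:Gq}
G(x,y)-\bar G(x-y)\preceq\br{x-y}^{-2}\qquad(y\in\cC_n).
\end{equation}
Let $p_*=2d/(d-2)=62/11<6$. Then $\sup_x\|G_x\|_{\ell^{p_*/2}(\cC_n)}\le Cn^{6/p_*-1}$. By Young's inequality this bounds the norm of $G$ from $\ell^{p_*'}(\cC_n)$ to $\ell^{p_*}(\cC_n)$. By duality,
\begin{equation}\label{eq:Sob}
\Big(n^{-3}\sum_{\cC_n}|f|^{p_*}\Big)^{2/p_*}\le C(\om)\,n^{-1}\cE(f)\qquad(f\in\cF).
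\end{equation}

For $y\in\cC$ and open edges $e$ of $\cC$ we claim that
\begin{equation}\label{eq:chiq}
\chi_n(y)\preceq n^{5/6},\qquad\chi_n(y)-\chi_n(x)\preceq(|x-y|\wedge n)^{5/6},\qquad\nabla_e\chi_n\preceq d_e^{-1/6}\frac n{n+|e|}.
\end{equation}
Within distance $O(n)$ of the origin this is Proposition~\ref{prop:chi}. Off $\cC_n$ the function $\chi_n$ is harmonic and vanishes at infinity. For a fixed $o\in\cC$ we have $G_o(y)\asymp\br y^{-1}$ on $\cC$. The maximum principle therefore gives $\chi_n(y)\preceq n^{5/6}(1\wedge n/|y|)$. For $|e|$ larger than a suitable multiple of $n$, Theorem~\ref{thm:inputs}(ii) then gives $\nabla_e\chi_n\preceq n^{11/6}|e|^{-2+\ep}$. This proves \eqref{eq:chiq}.

We also need a small auxiliary potential outside $nD$. Its only role is to make the transformed form below Markovian. Put
\[
\mu(y)=n^{1/12}\,d_y^{-1/3}(n+|y|)^{-2}\one_{\{y\notin\La_n\}},\qquad\zeta=\sum_{y\in\cC}\mu(y)G_y.
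\]
For $j=1,2$ and $z\in\Z^3$,
\[
\sum_y\br{z-y}^{-j}\mu(y)\le Cn^{1/12}(n+|z|)^{2/3-j+\ep}.
\]
For the points with $|y|=O(n)$, use H\"older's inequality with exponents $3/2$ and $3$, together with $\sum d_y^{-1}\le Cn^2\log n$, the sum running over such points outside $\La_n$. For the other points, $\mu(y)\asymp n^{1/12}|y|^{-7/3}$. By \eqref{eq:G01} it follows that
\begin{equation}\label{eq:zeta}
\zeta\preceq n^{-1/4},\qquad\nabla_e\zeta\preceq n^{-1/12}(n+|e|)^{-7/6},\qquad\zeta(y)-\zeta(x)\preceq n^{-13/12}(|x-y|\wedge n)^{5/6}.
\end{equation}
Here the third bound follows from the first two. In the same way, taking moments first,
\begin{equation}\label{eq:sums}
\begin{gathered}
\sum_y\mu(y)G_x(y)^2\preceq n^{-5/4},\qquad\sum_e\br{e-x}^{5/6}(\nabla_eG_x)^2\preceq1,\\
\sum_e(\br{e-x}\wedge n)^{5/3}(\nabla_eG_x)^2\preceq n^{2/3}.
\end{gathered}
\end{equation}

\subsection{Absorbing the potential into the conductances}
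On $\cC$ put $\ell=\zeta-\kappa\chi_n$, $h=e^\ell$ and
\[
q(y)=\sum_z\om_{yz}\big(e^{\ell(z)-\ell(y)}-1-\ell(z)+\ell(y)\big)\ge0.
\]
By \eqref{eq:chiq} and \eqref{eq:zeta}, we have $h-1\preceq n^{-1/6}$ and $q(y)\preceq d_y^{-1/3}(n+|y|)^{-2}$. In particular $q\le\mu$ off $\cC_n$. On $\cC_n$ the same bounds give
\begin{equation}\label{eq:q}
n^2q(x)-\frac{9\la^2}2\sum_{e\ni x}\om_e(\nabla_e\chi_n)^2\preceq n^{-1/4}.
\end{equation}
Moreover $Lh/h=q+L\ell=q-\mu+\kappa v\one_{\La_n}$. For finitely supported $f$, summation by parts therefore gives
\begin{equation}\label{eq:gs}
\begin{split}
\cE(hf)+\sum_{\cC_n}(\kappa v+q)h^2f^2&=\sum_{e=\{y,z\}}\om_eh(y)h(z)(\nabla_ef)^2+\sum_{\cC\setminus\cC_n}(\mu-q)h^2f^2\\
&=:\hat\cE(f).
\end{split}
\end{equation}
The form $\hat\cE$ is a Dirichlet form, and $\hat\cE\ge\frac12\cE$. Let $\hat G$ be its Green function.

\begin{lemma}\label{lem:hatG}
We have
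\[
h(x)^2\hat G(x,x)-G(x,x)-\kappa\beta_{\La_n}(x)\preceq n^{-13/12},\qquad\|\hat G_x-G_x\|_{\ell^3(\cC_n)}\preceq n^{-1/8}.
\]
\end{lemma}

\begin{proof}
The Green functions of large finite sets increase to $G_x$, and they converge both in $\cE$ and in $\ell^2(\mu)$. So $G_x$ lies in the completion of the finitely supported functions under $\hat\cE$. Put
\[
\mathcal B=h(x)^{-2}\hat\cE-\cE,\qquad\Delta=h(x)^2\hat G_x-G_x.
\]
The reproducing properties of $G$ and $\hat G$ give, for $f$ in that completion,
\begin{equation}\label{eq:Delta}
h(x)^{-2}\hat\cE(\Delta,f)=-\mathcal B(G_x,f).
\end{equation}
The weight of the edge $e=\{y,z\}$ in $\mathcal B$ is $\om_e(e^{\ell_e}-1)$, where
\[
\ell_e=\ell(y)+\ell(z)-2\ell(x)\preceq n^{-1}(\br{e-x}\wedge n)^{5/6}.
\]
By \eqref{eq:sums},
\[
\mathcal S:=\sum_e\om_e\ell_e^2(\nabla_eG_x)^2+\sum_y\mu(y)G_x(y)^2\preceq n^{-5/4}.
\]
The Cauchy--Schwarz inequality gives $|\mathcal B(G_x,f)|\le C\mathcal S^{1/2}\hat\cE(f)^{1/2}$. Taking $f=\Delta$ in \eqref{eq:Delta}, we get $\hat\cE(\Delta)\le C\mathcal S$. By \eqref{eq:Sob}, $\|\Delta\|_{\ell^3(\cC_n)}\le Cn^{1/2}\mathcal S^{1/2}\preceq n^{-1/8}$. Since $\|G_x\|_{\ell^3(\cC_n)}\preceq1$, the second claim follows.

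Taking $f=G_x$ in \eqref{eq:Delta}, we get
\[
\Delta(x)=\cE(\Delta,G_x)=-\mathcal B(G_x,G_x)-\mathcal B(G_x,\Delta)=-\sum_e\om_e\ell_e(\nabla_eG_x)^2+O(\mathcal S).
\]
By \eqref{eq:beta}, the part $-\kappa\chi_n$ of $\ell$ contributes exactly $\kappa\beta_{\La_n}(x)$. By \eqref{eq:zeta} and \eqref{eq:sums}, the contribution of $\zeta$ is $\preceq n^{-13/12}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under $P^\om_{\rm GFF}$ the restriction of $\varphi$ to $\cC_n$ has density proportional to $\exp(-\frac12\inf\cE(f))$, where the infimum is over finitely supported extensions $f$. Identify $\cC_n$ with $E_n=\cC_n/n\subset D$, and set
\[
\phi=\sqrt n\,\varphi/h,\qquad m_n(\{x\})=\frac{h(x)^4}{\theta n^3},\qquad\br{\phi,A_n\phi}=n^{-1}\inf\{\hat\cE(f):f=\phi\text{ on }\cC_n\}.
\]
Then $C_n=n\hat G$. By \eqref{eq:gs}, the law of $\phi$ under $\nu_n^\om$ is exactly \eqref{eq:abstract}, with coupling $\theta\la$ and with
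\[
r_n(x)=\frac\theta{h(x)^2}\Big(r-a_n-3\la nv(x)-n^2q(x)+3\la nh(x)^2\hat G(x,x)\Big)-6\theta\la^2\sum_{y\in\cC_n}h(y)^4\hat G(x,y)^3.
\]
We check the conditions of Lemma~\ref{lem:key}. The form of $A_n$ is the trace of a Dirichlet form, so it is Markovian. The Sobolev inequality follows from \eqref{eq:Sob}. By the ergodic theorem $m_n$ converges to Lebesgue measure on $D$, which is (1). By \eqref{eq:Gq} and Lemma~\ref{lem:hatG}, condition (2) holds with $C(x,y)=\bar G(x-y)$.

It remains to study $r_n$. Since $G(x,x)-v(x)=\bar g$, the terms of order $n$ cancel against $a_n$. We also have $h-1\preceq n^{-1/6}$ and $s_n\preceq1$. Lemma~\ref{lem:hatG} and \eqref{eq:q} therefore give, uniformly in $x$,
\[
r_n(x)=\theta\Big(r+9\la^2\gamma_{\La_n}(x)+6\la^2\Big[s_n-\sum_{y\in\cC_n}G(x,y)^3\Big]\Big)+o(1).
\]
By Corollary~\ref{cor:fields} the square bracket equals $\EE\sigma(0)-\sigma_{\La_n}(x)+\theta w_n(x)+o(1)$, where
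\[
w_n(x)=\sum_{y\in\Z^3}\big(\one_{\{|y-x|\le n\}}-\one_{\{y\in\La_n\}}\big)\bar G(x-y)^3.
\]
We have $|w_n(x)|\le C+C|\log(\dist(x,\La_n^c)/n)|$, so $w_n$ is bounded in every $L^p(m_n)$. As a function on $E_n$ it converges, locally uniformly in $D$, to
\[
w(x)=\int_{\R^3}\big(\one_{\{|y-x|\le1\}}-\one_D(y)\big)\bar G(x-y)^3\,\md y.
\]
By \eqref{eq:stat}, both $\gamma_{\La_n}-\gamma$ and $\sigma_{\La_n}-\sigma$ are $\preceq\dist(x,\La_n^c)^{-1/7}$. So they tend to zero in every $L^p(m_n)$. Now apply the ergodic theorem to $\gamma$, $\sigma$ and their powers. It shows that $r_n$ is bounded in every $L^p(m_n)$, and that (3) holds with limit
\begin{equation}\label{eq:rlim}
\theta(r+9\la^2\Gamma)+6(\theta\la)^2\,w.
\end{equation}

So Lemma~\ref{lem:key} applies. By \eqref{eq:laplace} and homogeneity, every $L^p(\nu_n)$ norm of $\br{f,\phi}$ is at most $C_p\|f\|_2$. Since $\Phi_n(f)=\br{fh^{-3},\phi}$ and $h\to1$ uniformly, the variables $\Phi_n(f)$ converge jointly in law and with all moments. Applying the moment bound to Fourier modes shows that $\Phi_n$ is bounded in mean square in $H^{-s'}(\R^3)$ for every $s'>3/2$. The supports lie in $\bar D$, so the sequence is tight in $H^{-s}(\R^3)$.

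The operator with kernel $\bar G$ on $L^2(D)$ dominates the Dirichlet Green operator of $-\bar a\Delta$ on $D$. By Weyl's law it is not of trace class, so the limit is not Gaussian.

For $\om\equiv a$ we have $\theta=1$, $\bar a=a$ and $\Gamma=0$, and this proves (i). In general, the limiting measure, the limiting covariance, the coupling $\theta\la$ and the mass \eqref{eq:rlim} coincide with those of the homogeneous model with parameters $(\bar a,\theta\la,\theta(r+9\la^2\Gamma))$. This proves (ii).
\end{proof}

\section{The sign of the mass anomaly at small contrast}

\begin{proof}[Proof of Proposition~\ref{prop:sign}]
Here $\delta$ is the contrast and $\cC=\Z^3$. The constants of Section~\ref{sec:corr} are uniform for small $\delta$. Identity \eqref{eq:rank} always applies, so every bound on $\partial_e$ gains a factor $\delta$.

Let $H$ be as in \eqref{eq:covH}. By Lemma~\ref{lem:green},
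\[
\big\|\partial_e\big(G(0,z)^2+G(0,-z)^2\big)-2\bar G(z)\,\partial_eH(0)\big\|_2\lesssim\delta\br z^{-2+\ep}\br e^{-2}\sum_\pm\br{e\pm z}^{-2}.
\]
Reflection symmetry, \eqref{eq:ES} and \eqref{eq:covH} then give
\begin{equation}\label{eq:tail}
\big|\E[G(0,z)^2v(z)]\big|=\big|\E[G(0,z)^2v(0)]\big|\lesssim\delta^2\br z^{-7/2+\ep}.
\end{equation}

Let $G^0$ be the Green function for unit conductances. By comparison of the forms, $G\to G^0$ uniformly as $\delta\to0$. Apply \eqref{eq:ES} to the difference of the two sides below, and use \eqref{eq:rank} and dominated convergence. This shows that, in every $L^p(\prob)$,
\[
\delta^{-1}\big(G(x,y)-\E G(x,y)\big)\longrightarrow-\sum_e\eta_e\,\nabla_eG^0_x\,\nabla_eG^0_y.
\]
In particular $\delta^{-2}\E v(0)^2\to\sum_e(\nabla_eG_0^0)^4>0$. Since $v=-L\chi$, the first term of \eqref{eq:Gamma} is at most $-c\delta^2$.

For fixed $R$ the same convergence gives
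\[
\delta^{-2}\sum_{|z|\le R}\E[G(0,z)^2v(0)]\longrightarrow2\sum_e\nabla_e\Psi_R\,(\nabla_eG^0_0)^3,\qquad\Psi_R=G_0^0*(G_0^0\one_{B(0,R)}).
\]
The function $G^0_0$ is even in each coordinate and nonincreasing in its absolute value, because the heat kernel is a product of one-dimensional kernels. The indicator of the ball has the same property, and the property is preserved under products and convolutions. Hence $\nabla_e\Psi_R\,\nabla_eG^0_0\ge0$ for every $e$, and the limit is nonnegative. By \eqref{eq:tail} we may let $R\to\infty$ uniformly in $\delta$. So the second term of \eqref{eq:Gamma} is at most $o(\delta^2)$.
\end{proof}

\appendix
\section{The remainder in the flow equation}\label{app}

We prove Lemma~\ref{lem:rem}, in the notation of Section~\ref{sec:key}. Fix $t\ge1$ and drop it from $W$, $\W^k$ and $\Y$. Write $U_{xy}=U(x)-U(y)$.

We use the Markov property through two inequalities. For $s>0$ and $0<\sigma\le1$,
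\begin{equation}\label{eq:markov}
\iint p_s(x,y)U_{xy}^2\le2s^{-2\sigma}\|U\|_{H^\sigma}^2,\qquad\|(1-P_s)U^2\|_{4/3}\lesssim s^{-\sigma}\|U\|_{H^\sigma}\|U\|_4.
\end{equation}
To prove them, put $j(x)=\int p_s(x,y)U_{xy}^2\,\md y+(1-P_s1)(x)U(x)^2$. Then
\[
\int j\le2\br{U,(1-P_s)U}\le2s^{-2\sigma}\|U\|^2_{H^\sigma}.
\]
The Cauchy--Schwarz inequality gives $|(1-P_s)U^2|\le j^{1/2}(2U^2+2P_sU^2)^{1/2}$. H\"older's inequality now yields the second bound.

\begin{lemma}\label{lem:chaos}
Let $g$ be a deterministic kernel with $|g|\le p_t$, and let $k=i+j\ge2$. Then $\Xi(x)=\int g(x,y)\,\wick{W(x)^iW(y)^j}\,\md y$ satisfies
\[
\|\Xi\|_4\le\xi_t\,t^{k\alpha},\qquad\|\Xi\|_{H^{-1}}\le\xi_t\,t^{k\alpha-1}.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:kernel} and Minkowski's inequality. By Wick's theorem, the covariance $\Sigma(x,x')$ of $\Xi$ is an integral against $g(x,y)g(x',y')$ of products of $k$ factors $C_t(z,z')$, with $z\in\{x,y\}$ and $z'\in\{x',y'\}$. Each such product is $\lesssim t^{2\alpha(k-2)}\sum_{z,z'}C_t(z,z')^2$. Since $P_t$ is a contraction on $L^{3/2}$,
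\[
E\br{\Xi,C_t\Xi}\le\|\Sigma\|_{L^{3/2}(m\otimes m)}\|C_t\|_{L^3(m\otimes m)}\lesssim t^{2\alpha(k-2)}\|C_t\|_{L^3(m\otimes m)}^3\lesssim t^{2k\alpha-2}.
\]
Also $\br{\Xi,(C-C_t)\Xi}\le t^{-2}\|\Xi\|_2^2$. This bounds the second moment of $\|\Xi\|_{H^{-1}}$, and Gaussian hypercontractivity bounds the higher ones.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rem}]
Let $\cR^j(U)$ be the part of $\cR_t(W+U)$ that is homogeneous of degree $j$ in $U$. Put $\|U\|_*=\|U\|_4+\|U\|_{H^{1/3}}$. We first show that
\begin{equation}\label{eq:parts}
|\cR^j(U)|\le\xi_t\,t^{-1-\delta}\times\begin{cases}\|U\|_{H^{7/8}},&j=1,\\ \|U\|_*^2,&j=2,\\ \|U\|_4^j,&3\le j\le6.\end{cases}
\end{equation}

\textbf{Step 1: terms that need no cancellation.} Expand $\|J_t\nabla V_t\|_2^2$. A term of degree $i$ in $W$, $j$ in $U$ and $l$ in $\rho_t$ has $i+j+2l=6$. By H\"older's inequality and \eqref{eq:kernel}, for every $\ep>0$ it is at most
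\[
\xi_t\,t^{-3+i\alpha+l/5+d(j/4-1)_++\ep}\,\|U\|_4^j.
\]
If $j\ge3$, or if $j\ge1$ and $l\ge1$, the exponent is at most $-\frac{23}{20}+\ep$. It remains to treat the linear and quadratic terms that do not contain $\rho_t$. Put $w(x,y)=\dot C_t(x,y)C_t(x,y)^2$. Then $0\le w\lesssim t^{4\alpha-3}p_t$ and $\dot b_t(x)=18\la^2\int w(x,y)\md y$.

\textbf{Step 2: the linear term.} This term is $-3\la^2\br{\W^2\dot C_t\W^3,U}+\br{\dot b_tW,U}$. We have
\[
\W^2(x)\W^3(y)=\wick{W(x)^2W(y)^3}+6C_t(x,y)\,\wick{W(x)W(y)^2}+6C_t(x,y)^2W(y).
\]
Integrate the first two summands against $\dot C_t(x,y)\,\md y$. By Lemma~\ref{lem:chaos} and interpolation, the resulting function has $H^{-7/8}$ norm at most $\xi_tt^{5\alpha-3-7/8}$. The third summand combines with the counterterm to give $9\la^2\iint w\,W_{xy}U_{xy}$. By the Cauchy--Schwarz inequality and \eqref{eq:markov}, this is at most $\xi_tt^{5\alpha-3-7/8}\|U\|_{H^{7/8}}$ in absolute value. The exponent equals $-9/8$.

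\textbf{Step 3: the quadratic term.} Use $U(x)U(y)=\frac12(U(x)^2+U(y)^2-U_{xy}^2)$. The quadratic term becomes
\[
\br{\Xi,U^2}+\frac94\la^2\iint\dot C_t(x,y)\W^2(x)\W^2(y)U_{xy}^2,
\]
where $\Xi=-\frac92\la^2\W^2\dot C_t\W^2-3\la^2W\dot C_t\W^3+\frac12\dot b_t$. H\"older's inequality with exponents $2,4,4$ and \eqref{eq:markov} bound the double integral by $\xi_tt^{4\alpha-3-1/3}\|U\|_{H^{1/3}}\|U\|_4$.

The mean of $\W^2\dot C_t\W^2$ is $2\int w\,\md y$, so it is cancelled by $\frac12\dot b_t$. Thus $\Xi$ has components only in the second and fourth chaos. Lemma~\ref{lem:chaos} gives $\|\Xi\|_4+t\|\Xi\|_{H^{-1}}\le\xi_tt^{4\alpha-3}$. With $s=t^{3/4}$, \eqref{eq:markov} yields
\[
|\br{\Xi,U^2}|\le\|P_s\Xi\|_2\|U\|_4^2+\|\Xi\|_4\|(1-P_s)U^2\|_{4/3}\le\xi_tt^{4\alpha-3}\big(s/t+s^{-1/3}\big)\|U\|_*^2.
\]
Since $4\alpha-3-\frac14=-1-\delta$, this proves \eqref{eq:parts}. By polarization, the same bounds hold for the associated symmetric multilinear forms.

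\textbf{Step 4: the constant term.} Choose $\dot e_t$ so that $\Upsilon=\cR_t(W-\la\Y)$ has mean zero. This choice is locally bounded by constants. For fixed data it is $O(t^{-3})$, because $E$ is finite.

Shift $B$ in the direction $\int_0^\cdot h$, where $\int\|h_s\|_2^2\md s=1$. The derivative of $W-\la\Y$ is $I_t(h')$, with $h'_s=h_s-3\la J_s(\W^2_sI_s(h))$. As in \eqref{eq:K} and \eqref{eq:F}, we have $N_t(h')\le\xi$ uniformly in $h$. Hence $\|I_t(h')\|_{H^{7/8}}\le\xi$.

The function $\cR_t$ is deterministic. So the derivative of $\Upsilon$ is the derivative of $\sum_{j\ge1}\cR^j$ at $-\la\Y$ in the direction $I_t(h')$. By \eqref{eq:parts} and \eqref{eq:Y}, it is at most $\xi_tt^{-1-\delta}$, uniformly in $h$. The Gaussian Poincar\'e inequality and hypercontractivity now give $|\Upsilon|\le\xi_tt^{-1-\delta}$.

Finally, for $U=K-\la\Y$,
\[
\cR_t(W+U)=\Upsilon+\cR^1(K)+\sum_{j=2}^6\big(\cR^j(U)-\cR^j(-\la\Y)\big).
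\]
Together with \eqref{eq:parts} and \eqref{eq:Y}, this gives the first estimate of the lemma. The polynomial $\cR^\circ_t$ has degree four. It agrees with $\cR_t(W+\cdot)$ up to degree two, and its other terms are covered by Step 1. This gives the second estimate.
\end{proof}

\end{document}
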